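# Square-root response: the failure of linear response at almost every Collet–Eckmann parameter, with and without noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the leading term in the response of a Collet–Eckmann attractor of an interval or circle map to a change of parameter, to small noise, or to both. It is of order one half. In transversal families we deduce that the physical average of a nontrivial observable is not ½-Hölder, hence not Whitney differentiable, on any set of Collet–Eckmann parameters of positive measure. With noise of size $\xi$ the parameter derivative exists and is $O(\xi^{-1/2}\log(1/\xi))$, but $\xi^{1/2}$ times this derivative is unbounded above and below as $\xi\to0$. The results apply to almost every non-regular quadratic map and to the rotation number of chaotic Arnold maps.

## 1. Introduction

### 1.1 The problem and previous results

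Marangio, Sedro, Galatolo, Di Garbo and Ghil [M+] study the noisy Arnold map
$$x_{n+1}=F(x_n)+\xi\Omega_n,\qquad F(x)=x+\tau-\tfrac{\epsilon}{2\pi}\sin 2\pi x,\qquad \epsilon>1, \tag{1.1}$$
with $\Omega_n$ uniform on $[-\frac12,\frac12]$. They prove that the rotation number is differentiable in $\tau$ when the chain is mixing. They also show by computer that it is not monotone for $(\epsilon,\xi)=(1.4,\,0.01)$. They stress that their method does not allow $\xi\to0$. The underlying question is whether smooth response is a property of the chaotic system or only an effect of the noise.

For smooth maps with critical points, the following was known.

- Ruelle [R1] suggested that the physical measure might be differentiable in the sense of Whitney on a large set of chaotic parameters. Linear response does hold along the topological class of a slowly recurrent unimodal map [BS1].
- For the quadratic family, Baladi, Benedicks and Schnellmann [BBS] proved the Whitney upper bound $|s|^{1/2}|\log|s||^{\Gamma}$, with $\Gamma>4$, at almost every Collet–Eckmann parameter.
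- Their lower bound $|s|^{1/2}$ holds at the countably many mixing Misiurewicz–Thurston parameters, for suitable observables, along a set accumulating at the parameter. As Baladi and Smania point out [BS2], this may still be compatible with Whitney differentiability. The papers [BS2, Se, ABP] are steps towards the typical case. The analogous problem for piecewise expanding maps is solved in [dLS].
- Shen [Sh] proved strong stochastic stability, without a rate. Rates are known for expanding and piecewise expanding maps [GM]. The zero-noise limit of the noisy derivative was proposed in [BBS, B] as a weaker form of linear response.

We show that both Whitney differentiability and this weaker form fail at almost every parameter, and we give the formula that replaces linear response.

### 1.2 Setting

Let $\mathbb T=\mathbb R/\mathbb Z$; intervals are rescaled and regarded as arcs. Let $M$ be $\mathbb T$, or a finite union of disjoint closed arcs $M_i$. Let $f$ be $C^\infty$ near $M$, with $f(M)\subset\operatorname{int}M$, and suppose that $f$ permutes the components cyclically.

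Let $\mathcal C\neq\emptyset$ be the critical set in $M$. For $c\in\mathcal C$ we always write
$$v=f(c),\qquad v_k=f^k(v),\qquad D_k=|Df^k(v)|.$$
We call $(f,M)$ a **CE attractor** if the following hold.

1. The Schwarzian derivative is negative. The critical points are nondegenerate, are not preperiodic, and have distinct images.
2. $D_k\ge C^{-1}\lambda^k$ for some $\lambda>1$ and all $c,k$ (the Collet–Eckmann condition).
3. One of the following holds.
   - $M=\mathbb T$, and the lengths of the lifted iterates of every arc tend to infinity. We then put $\Lambda=\mathbb T$.
   - There is a set $\Lambda$, consisting of one closed arc in each $M_i$, with $\mathcal C\subset\operatorname{int}\Lambda$, such that for every arc $J\subset M$ and all large $n$ the set $f^n(J)$ is a component of $\Lambda$.

There is then a unique absolutely continuous invariant probability $\mu=\rho\,dx$ on $M$. Its density has a Lebesgue value $\rho(c)>0$ at each critical point (§2).

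Let $\varphi$ be Lipschitz. Call it **trivial** if all periodic orbits in $\Lambda$ have the same $\varphi$-average. That common value is then $\int\varphi\,d\mu$ (Lemma 8).

Put $\varsigma_c=\operatorname{sign}f''(c)$ and $b_c=(2/|f''(c)|)^{1/2}$. For a small fixed $r_*>0$, define the spike $\sigma_c$ by
$$\sigma_c(v+\varsigma_cu)=b_c(u^{-1/2}-r_*^{-1/2})\quad(0<u<r_*),$$
and $\sigma_c=0$ elsewhere. For small $z$ define the **response function**
$$W_c(z)=\sum_{k\ge0}W_{c,k}(z),\qquad W_{c,k}(z)=\int\big[\varphi(f^k(y+z))-\varphi(f^ky)\big]\sigma_c(y)\,dy .$$
We will see that the series converges and that
$$|W_c(z)-W_c(z')|\le C|z-z'|^{1/2}\log(1/|z-z'|). \tag{1.2}$$

Finally, let $f_t$ be a $C^\infty$ family with a finite-dimensional parameter. Let $E$ be a set of parameters, for each of which a CE attractor $(f_t,M_t)$ is given. For $t\in E$ and $f=f_t$ put
$$R(t)=\int\varphi\,d\mu_t,\qquad \mathcal J_c(s)=\sum_{j\ge0}\frac{(\partial_tf_t\cdot s)(f^jc)}{Df^j(v)} .$$
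The family is **transversal** at $t$ if the linear forms $\mathcal J_c$, $c\in\mathcal C$, are independent.

### 1.3 Results

**Theorem A (response formula).**

(i) *Let $(f,M)$ be a CE attractor. Let $\Omega_j$ be i.i.d. in $[-1,1]$, with mean zero and a density of bounded variation. For small $\xi$ and $|s|\le\xi$, the chain $x_{n+1}=f(x_n)+s+\xi\Omega_n$ has a unique stationary probability on $M$. Its $\varphi$-average $R_\xi(s)$ is $C^1$ in $s$, and for some $\eta>0$,*
$$R_\xi(s)=\int\varphi\,d\mu+\sum_{c}\rho(c)\,\mathbb E\,W_c\Big(\sum_{j\ge0}\frac{s+\xi\Omega_j}{Df^j(v)}\Big)+e_\xi(s),\qquad |e_\xi|+\xi|e_\xi'|\le C\xi^{1/2+\eta}.$$

(ii) *The set $E$ is a countable union of sets $E_k$, independent of $\varphi$, with the following property. For each $t\in E_k$ there is $\eta>0$ such that*
$$R(t+s)-R(t)=\sum_c\rho(c)\,W_c(\mathcal J_c(s))+O(|s|^{1/2+\eta})\qquad(s\to0,\ t+s\in E_k).$$

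No slow recurrence or transversality is assumed here.

Say that a quantity **oscillates unboundedly** if its upper limit is $+\infty$ and its lower limit is $-\infty$.

**Theorem B (failure of linear response).** *Suppose the family is transversal at every $t\in E$. There is a null set of parameters, independent of $\varphi$, such that the following holds for every other $t\in E$ at which $\varphi$ is nontrivial.*

(i) *Let $t\in E_k$ and $A\subset E_k$. Suppose $\operatorname{dist}(t+ue,A)=o(|u|)$ as $u\to0$, for some vector $e$ not annihilated by all $\mathcal J_c$. Then*
$$\frac{R(t')-R(t)}{|t'-t|^{1/2}}$$
*oscillates unboundedly as $t'\to t$ in $A$.*

(ii) *For $f=f_t$, the quantity $\xi^{-1/2}(R_\xi(0)-R(t))$ oscillates unboundedly as $\xi\to0$. So does $\xi^{1/2}R_\xi'(0)$, provided that $j_c:=\sum_{j\ge0} 1/Df^j(v)\ne0$ for some $c$.*

*In particular, $R$ is not ½-Hölder on any subset of $E$ of positive measure on which $\varphi$ is nontrivial.*

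**Corollary C (quadratic family).** *Theorems A and B apply to $f_t(x)=t-x^2$, with $E$ of full measure among the parameters $t\in[-\frac14,2]$ that have no attracting cycle. Moreover $j_c\ne0$ on $E$.*

This gives a dichotomy. Where $\varphi$ is trivial, $R$ is the average over a periodic orbit. Where it is nontrivial, $R$ is Whitney differentiable on no set of positive measure, and almost everywhere the noisy derivative has no zero-noise limit.

For example, for almost every $a$ the observable $e^{ax}$ is nontrivial at almost every $t\in E$. Indeed, the difference of its averages over two distinct cycles is a nonzero analytic function of $(t,a)$.

For (1.1), let $\mathcal D$ be the set of $(\tau,\epsilon)$, $\epsilon>1$, for which both critical points are Collet–Eckmann and the lifted iterates of every arc grow to infinite length. Write $\mathrm{rot}_\xi$ for the almost sure rotation number, and $\mathrm{rot}_0$ for that of Lebesgue-almost every noiseless orbit.

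**Corollary D (Arnold family).** *For almost every $(\tau,\epsilon)\in\mathcal D$, the chain (1.1) is mixing for all small $\xi$,*
$$|\mathrm{rot}_\xi-\mathrm{rot}_0|+\xi\,|\partial_\tau\mathrm{rot}_\xi|\le C\xi^{1/2}\log(1/\xi),$$
*and $\xi^{1/2}\partial_\tau\mathrm{rot}_\xi$ oscillates unboundedly as $\xi\to0$.*

*For almost every $\epsilon$, the function $\tau\mapsto\mathrm{rot}_0$ is not ½-Hölder on any positive-measure subset of $\mathcal D_\epsilon=\{\tau\in[0,1]:(\tau,\epsilon)\in\mathcal D\}$. Finally, $|\mathcal D_\epsilon|\to1$ as $\epsilon\to\infty$.*

So negative response, found in one example in [M+], occurs at almost every point of $\mathcal D$, with arbitrarily steep slopes. We do not address whether almost every Arnold parameter is hyperbolic or Collet–Eckmann.

**Idea of the proof.** The density $\rho$ has inverse square-root spikes along the critical orbits (compare [R2]). A perturbation moves all of them, and the displacements telescope into one displacement of the first spike. We prove this in $L^1$ for every sequence of perturbations, using estimates for the unperturbed map only.

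The function $W_c$ is a half-integral of the distribution $\sum_k\varphi\circ f^k$; half-order calculus was brought to this problem in [BS2]. This distribution has logarithmic singularities at periodic points, and each passage through a critical point doubles their strength. Typical critical orbits reproduce arbitrarily many doublings.

**Conventions.** The constants $C$ (large) and $\eta>0$ (small) may change from line to line. The norm $\|\cdot\|$ is that of $L^1(\mathbb T)$, and functions on $M$ are extended by zero. Lengths of images of arcs are measured in the lift. We write $L$ for the transfer operator of $f$, $h_*$ for push-forward of densities, $T_zg=g(\cdot-z)$, and $\varphi_n=\sum_{j<n}\varphi\circ f^j$.

## 2. The unperturbed transfer operator

Put $d(x)=\operatorname{dist}(x,\mathcal C)\asymp|f'(x)|$. By conditions 1 and 3, all periodic points are repelling and preperiodic points are dense. Moving the endpoints of $M$ slightly inwards, we may assume that they are preperiodic.

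Put $V=f(\mathcal C)\cup\partial M$ and $d_V=\operatorname{dist}(\cdot,V)$. With the notation $v_k,D_k$ extended to all $v\in V$, we have
$$D_k\ge C^{-1}\lambda^k,\qquad D_{k+1}\asymp D_k\,d(v_k),\qquad d(v_k)\ge C^{-k-1}. \tag{2.1}$$

For $0<a\le1$ we measure regularity at scale $a$ by the norm
$$[g]_a=\inf_{g_1\in W^{1,1}(\mathbb T)}\big(\|g-g_1\|+a\|g_1\|+a\|g_1'\|\big).$$
The mollification $g^a$ at scale $a$ satisfies $\|g-g^a\|+a\|(g^a)'\|+a^2\|(g^a)''\|\le C[g]_a$. If $h$ is bi-Lipschitz with $|h-\mathrm{id}|\le a$ and $|h'-1|\le b\le\frac12$, then
$$\|h_*g-g\|\le C[g]_a+Cb\|g\|. \tag{2.2}$$
Both facts follow by treating $g_1$ and $g-g_1$ separately.

### 2.1 Inverse branches

Let $\psi$ be a branch of $f^{-n}$ on $B(y,r)$, and let $y'$ be an endpoint of this ball. Negative Schwarzian derivative implies that $|\psi'|^{-1/2}$ is concave. Hence $|\psi'|$ is convex, and
$$|\psi''(y)|\le\frac2r|\psi'(y)|,\qquad \frac r4|\psi'(y)|\le|\psi(y')-\psi(y)|\le4r|\psi'(y')|. \tag{2.3}$$

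Let $r_n(x)$ be the largest $r\le r_*$ such that the branch $\psi$ with $\psi(f^nx)=x$ is defined on $B(f^nx,r)$ and takes values in $M\setminus V$. Applying (2.3) to $f^j\circ\psi$ gives
$$d_V(x)\ge\frac{r_n(x)}{4|Df^n(x)|},\qquad d(f^jx)\ge\frac{r_n(x)|Df^j(x)|}{4|Df^n(x)|}\quad(j<n). \tag{2.4}$$

Suppose $r_n(x)<r_*$. At one endpoint $y'$ of the ball, one of two things happens.

- $\psi(y')=v\in V$. We then put $k=n$.
- $f^{n-k-1}\psi(y')=c\in\mathcal C$ for some $0\le k<n$. We then put $v=f(c)$.

We say that $x$ has **type** $(v,k)$, choosing one type if there are several. In both cases $y'=v_k$, so $r_n(x)=|f^nx-v_k|$. By (2.3),
$$|f^{n-k}x-v|\le4r_n(x)/D_k,\qquad\text{and}\qquad |f^{n-k-1}x-c|^2\le Cr_n(x)/D_k\ \text{ if }k<n. \tag{2.5}$$
Let $X_{v,k}$ be the set of points of type $(v,k)$, and let $X_*=\{r_n=r_*\}$.

A **weight** is a locally Lipschitz function $w>0$ on $M\setminus V$ with $w\le d_V^{-1/2}$ and $|w'|\le2w/d_V$. The constant $1$ is a weight. The next lemma is in the spirit of the Poincaré series estimates of [GS].

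**Lemma 1.** *If $r_*$ is small, then for every weight $w$ and every $n$,*
$$L^n(w1_{X_*})\le C\|w\|,\qquad L^n(w1_{X_{v,k}})(y)\le \frac{C\,m_k}{(D_k|y-v_k|)^{1/2}},$$
*where $m_n=1$ and $m_k=\|w\|^\eta$ for $k<n$.*

*Proof.* Let $x=\psi(y)$ and $r=r_n(x)$, and let $I$ be either half of $B(y,r)$. By (2.3), (2.4) and the bound on $w'$,
$$w(x)|\psi'(y)|\le\frac Cr\int_{\psi(I)}w .$$
Distinct branches on $I$ have disjoint images. So $X_*$ contributes at most $C\|w\|/r_*$, and $X_{v,k}$ at most $C\|w\|/|y-v_k|$.

Put $\mathcal M_j=\sup_{c,u}u^{-1}\int_{B(c,u)}L^jw$ and $\mathcal M_{-1}=1$. For type $(v,k)$ take $I$ to be the half ending at $v_k$. By the estimate behind (2.5):

- if $k=n$, then $\psi(I)\subset B(v,4r/D_n)$;
- if $k<n$, then $f^{n-k-1}\psi(I)\subset B(c,C(r/D_k)^{1/2})$.

Summing over branches gives
$$L^n(w1_{X_{v,k}})(y)\le C\mathcal M_{n-k-1}(D_k|y-v_k|)^{-1/2}\,1_{|y-v_k|<r_*}, \tag{2.6}$$
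with $C$ independent of $r_*$. It remains to show that $\mathcal M_n\le C\|w\|^\eta$ for $n\ge0$.

Radii $u\ge r_*$ contribute at most $\|w\|/r_*$ to $\mathcal M_n$, so let $u<r_*$. The mean of $(D_k|y-v_k|)^{-1/2}$ over $B(c,u)$ is at most $C(D_kd(v_k))^{-1/2}\le CD_{k+1}^{-1/2}$. Only indices with $d(v_k)<2r_*$ contribute, and these are large when $r_*$ is small. We can therefore fix $r_*$ so that the types with $k<n$ contribute at most $\frac12\max_{0\le j<n}\mathcal M_j$ in total.

Type $(v,n)$ contributes at most $C\lambda^{-n/2}$. It also contributes at most $C\|w\|/d(v_n)\le C^{n+1}\|w\|$: use the pointwise bound $C\|w\|/|y-v_n|$ if $u\le d(v_n)/2$, and the total mass otherwise. The smaller of the two bounds is at most $C\|w\|^\eta$. Thus
$$\mathcal M_n\le C\|w\|^\eta+\tfrac12\max_{0\le j<n}\mathcal M_j,$$
and induction completes the proof. ∎

We also take $r_*$ so small that $B(f(c),2r_*)\subset M$ for all $c$.

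**Lemma 2.** *Let $g$ be locally Lipschitz where $r_n>0$, with $|g|\le\bar g$ and $|g'|\le\bar g\,|Df^n|/r_n$. Then*
$$[L^ng]_a\le C\int\bar g\,\min(1,a/r_n).$$
*In particular, if $w$ is a weight, $|g|\le w$ and $|g'|\le w/d_V$, then*
$$[L^ng]_a\le Ca^{1/2}\big(\|w\|^\eta+\lambda^{-n/2}\big). \tag{2.7}$$

*Proof.* Let $\zeta=\min(1,(r_n/a-1)_+)$. Since $|r_n'|\le|Df^n|$, (2.3) shows that $L^n(g\zeta)$ is Lipschitz, with derivative bounded by $CL^n(\bar g\,1_{r_n\ge a}/r_n)$. Also $\|L^n(g-g\zeta)\|\le\int_{r_n\le2a}\bar g$. This proves the first claim. For the second, take $\bar g=4w$, as allowed by (2.4), and integrate the bounds of Lemma 1. ∎

### 2.2 Mixing

We use the following theorem of Bruin, Luzzatto and van Strien [BLS, Theorems 1 and 2]. It holds for interval and circle maps and is proved with the towers of [Y].

> There is an absolutely continuous invariant probability $\mu=\rho\,dx$. On each component of its support, the return map has exponential decay of correlations between bounded and Hölder observables.

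The density is bounded below on the base of the tower, hence on $\Lambda$ by condition 3. So $\mu$ is the only absolutely continuous invariant probability on $M$. By (2.7), the Cesàro averages of $L^n1$ are precompact in $L^1$. They therefore converge to $|M|\rho$, and $[\rho]_a\le Ca^{1/2}$.

Let $\rho^i$ be the normalized restriction of $\rho$ to $M_i$, the components being labelled in cyclic order. We need mixing in the following form: there is $\theta<1$ such that
$$\Big\|L^ng-\sum_i\Big(\int_{M_i}g\Big)\rho^{i+n}\Big\|\le C[g]_{\theta^n}\qquad(g\in L^1(M)). \tag{2.8}$$

To deduce it, note first that the cited theorem and the uniform boundedness principle bound the left side by $C\theta^n\|b\|_{\rm Lip}$ when $g=b\rho$.

Next let $\|g\|_{\mathrm{Lip}(M)}\le1$. A fixed iterate $G$ of $g$ is supported in $\Lambda$ and has $[G]_a\le Ca^{1/2}$. On $\Lambda$, let $b$ be the quotient of the mollification of $G$ at scale $a$ by that of $\rho$ at scale $a^4$. Then $\|b\rho-G\|\le Ca^{1/2}$ and $\|b\|_{\rm Lip}\le Ca^{-9}$. Optimizing $a$ gives exponential decay for Lipschitz $g$.

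Finally, a general $g$ is within $C[g]_a$ of $g^a|_M$, whose Lipschitz norm is at most $Ca^{-3}[g]_a$. Increasing $\theta$ gives (2.8).

Fix $\hat r>0$ such that arcs of length $\hat r$ have $\rho^i$-mass at most $\frac12$ for every $i$. Applying (2.8) to indicator functions gives, as in [RL],
$$|f^nI|\le\hat r\quad\Longrightarrow\quad|f^jI|\le C\theta^{n-j}\quad(0\le j\le n). \tag{2.9}$$

**Lemma 3.** *There is $\rho(c)>0$ with $\int_{B(c,u)}|\rho-\rho(c)|\le Cu^{1+\eta}$ for small $u$.*

*Proof.* On $B(c,u)$, split $L^n1$ into two parts. The first comes from branches that are defined on $B(c,\sqrt u)$ with values in $M\setminus V$. It has bounded mean, and by (2.3) it varies by a factor $1+O(\sqrt u)$.

The remaining branches have types $(v,k)$ with $d(v_k)\le3\sqrt u$, so $k\ge\eta\log(1/u)-C$. By Lemma 1 their mean is at most the sum of $CD_{k+1}^{-1/2}$ over these $k$, which is $O(u^\eta)$.

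So $L^n1$, and hence $\rho$, has mean oscillation $O(u^\eta)$ on $B(c,u)$. Summing over dyadic radii gives the estimate. Positivity holds because $\rho$ is bounded below on $\Lambda$. ∎

## 3. A response formula for every sequence of perturbations

Since $[\sigma_c]_a\le Ca^{1/2}$, the bounds (2.2) and (2.8), together with the Lipschitz bound for $\varphi\circ f^k$, give
$$|W_{c,k}(z)-W_{c,k}(z')|\le C\min\big(|z-z'|^{1/2},\ \theta^{k/2},\ C^k|z-z'|\big). \tag{3.1}$$
This proves (1.2).

**Proposition 4.** *Let $\delta$ be small and $N=\lceil\log^4(1/\delta)\rceil$. Let $h_j=\mathrm{id}+\omega_j$, with indices modulo $N$, satisfy $\|\omega_j\|_{C^1}\le\delta$. Then, uniformly in the $h_j$,*
$$\int\varphi\circ h_N\circ f\circ\cdots\circ h_1\circ f\,d\mu=\int\varphi\,d\mu+\sum_c\rho(c)\sum_{j=1}^NW_{c,N-j}\Big(\sum_{i=0}^{N-1}\frac{\omega_{j+i}(v_i)}{Df^i(v)}\Big)+O(\delta^{1/2+\eta}).$$

*Proof.* Let $K=\lfloor\kappa\log(1/\delta)\rfloor$. By (2.1) we can fix $\kappa>0$ so small that the following holds for $k\le K$ and each critical value $v$. On $B(v,\delta^{1/2})$, the map $f^k$ stays at distance at least $\delta^{1/100}$ from $\mathcal C$, and $|Df^k|^{\pm1}$ and $|D^2f^k|$ are at most $\delta^{-1/100}$.

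Put $\beta=\delta^{1/2-\alpha}$. Here $0<\alpha<1/100$ is small compared with $\kappa\log\lambda$ and with the exponents in (2.7) and Lemma 3. Call $g$ a **packet** at the critical value $v$ if it is supported in $B(v,C\beta^2)$ and $[g]_a\le Ca^{1/2}$ for all $a\le1$.

**Step 1: moving a packet.** We claim that if $g$ is a packet and $h=\mathrm{id}+\omega$ with $\|\omega\|_{C^1}\le\delta$, then
$$[L^kg]_\delta\le C\delta^{1/2+\eta}\qquad(k>K), \tag{3.2}$$
$$\|h_*L^kg-L^kT_zg\|\le C\delta^{1/2+\eta}\qquad(k\ge0),\quad\text{where }z=\omega(v_k)/Df^k(v). \tag{3.3}$$

Take $a=\delta^{1+\alpha}$. Then $\|g-g^a\|\le Ca^{1/2}$, $|g^a|\le Ca^{-1/2}$ and $|(g^a)'|\le Ca^{-3/2}$. The weight $w=\min(d_V^{-1/2},\beta^2d_V^{-3/2})$ has $\|w\|\le C\beta$, and $\delta^{5\alpha}g^a$ satisfies the hypotheses of (2.7) for this weight. Hence for $k>K$,
$$[L^kg]_\delta\le C\delta^{(1+\alpha)/2}+C\delta^{1/2-5\alpha}(\beta^\eta+\lambda^{-K/2}).$$
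This is (3.2). Since $\|T_zg-g\|\le C(\delta/D_k)^{1/2}$, it also gives (3.3) for $k>K$.

For $k\le K$ we have $h_*L^kg=L^k\Theta_*g$, where $\Theta=f^{-k}\circ h\circ f^k$ near $v$. On $B(v,C\beta^2)$, the mean value theorem gives
$$\Theta(y)=y+z+O(\delta^{3/2}),\qquad\Theta'=1+O(\delta^{9/10}).$$
By (2.2), $\|\Theta_*g-T_zg\|\le C\delta^{3/4}$. This proves (3.3).

**Step 2: removing the spikes.** Let $\chi_c$ equal $1$ on $B(c,\beta)$, vanish outside $B(c,2\beta)$, and be linear in between. Put $\chi=\sum_c\chi_c$ and $\hat\sigma_c=L\chi_c$.

By the Morse lemma, $\hat\sigma_c$ is a packet with the same leading singularity as $\sigma_c$, and $\hat\sigma_c-\sigma_c$ has variation $O(1/\beta)$. So for $|z|\le C\delta$,
$$\|(T_z-1)(\hat\sigma_c-\sigma_c)\|\le C\delta^{1/2+\alpha}. \tag{3.4}$$
We claim that
$$\Big[\rho-\sum_c\rho(c)\sum_{k=0}^KL^k\hat\sigma_c\Big]_\delta\le C\delta^{1/2+\eta}. \tag{3.5}$$

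By Lemma 3, replacing $\sum_c\rho(c)\chi_c$ by $\chi\rho$ costs $CK\beta^{1+\eta}$, which is acceptable by the choice of $\alpha$. The resulting function is the Cesàro limit of $|M|^{-1}L^ng_n$, where
$$g_n=1-\sum_{k=0}^K\chi\circ f^{n-k-1}.$$
By the choice of $K$, the summands have disjoint supports. By (2.4), $|g_n'|\le8|Df^n|/r_n$. So Lemma 2 applies with $\bar g=8\cdot1_{\{g_n\ne0\}}$.

If $x$ has type $(v,k)$ with $k\le K<n$ and $g_n(x)\ne0$, then $d(f^{n-k-1}x)\ge\beta$. By (2.5), $r_n(x)\gtrsim D_k\beta^2$. Lemma 1 with $w=1$ now gives
$$[L^ng_n]_\delta\le C\delta+C\sum_{v}\Big(\sum_{k\le K}\frac{\delta}{D_k\beta}+\sum_{k>K}\frac{\delta^{1/2}}{D_k^{1/2}}\Big)\le C\delta^{1/2+\eta}.$$
This proves (3.5).

**Step 3: telescoping.** In this step only, put $\omega_j=0$ for $j\le0$. For $0\le n\le N$ define
$$z_c(j,n)=\sum_{i=0}^{n-j}\frac{\omega_{j+i}(v_i)}{Df^i(v)},\qquad u_n=\rho+\sum_c\rho(c)\sum_{j=-K}^nL^{n-j}(T_{z_c(j,n)}-1)\hat\sigma_c .$$
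Then $u_0=\rho$, $z_c(n,n-1)=0$ and $|z_c(j,n)|\le C\delta$. With $H_n=(h_n)_*$ we have the identity
$$\begin{aligned}H_nLu_{n-1}-u_n={}&(H_n-1)\Big(\rho-\sum_c\rho(c)\sum_{k=0}^{n+K}L^k\hat\sigma_c\Big)\\&+\sum_c\rho(c)\sum_{j=-K}^n\big(H_nL^{n-j}T_{z_c(j,n-1)}-L^{n-j}T_{z_c(j,n)}\big)\hat\sigma_c .\end{aligned}$$
The first line has norm $O(N\delta^{1/2+\eta})$ by (2.2), (3.2) and (3.5). So does the second, by (3.3). Since $H_nL$ does not increase $L^1$ norms,
$$\|H_NL\cdots H_1L\rho-u_N\|\le CN^2\delta^{1/2+\eta}.$$

Replace $\hat\sigma_c$ by $\sigma_c$ using (3.4), and integrate against $\varphi$. The terms with $j\le0$ are negligible by (3.1). For $j\ge1$ put $k=N-j$. The argument $z_c(j,N)$ differs from the cyclic sum in the statement by $O(\delta\lambda^{-k})$. By (3.1), this changes $W_{c,k}$ by at most
$$C\min(\delta^{1/2}\lambda^{-k/2},C^k\delta)\le C\delta^{1/2+\eta}.$$
Powers of $N$ are absorbed by decreasing $\eta$. ∎

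## 4. Proof of Theorem A

### 4.1 The deterministic formula

For $t\in E$ choose $M'\subset M_t$ with $\Lambda_t\subset\operatorname{int}M'$. It is either $\mathbb T$ or a union of arcs with rational endpoints, one in each component. Choose also rational constants $C,\theta$ for which (2.8) holds. The sets $E_k$ are the level sets of $(M',C,\theta)$.

Fix $t\in E_k$ and put $f=f_t$. The critical values are distinct, so we can choose a smooth family of diffeomorphisms $A_s$, with $A_0=\mathrm{id}$, carrying them to the critical values of $f_{t+s}$. The Morse lemma with parameters then gives a smooth family $B_s$, with $B_0=\mathrm{id}$, such that $f_{t+s}\circ B_s=A_s\circ f$ on $M$. Thus $B_s$ conjugates $h\circ f$ to $f_{t+s}$, where $h=B_s^{-1}\circ A_s$.

Let $a,b,X$ be the terms linear in $s$ of $A_s,B_s,f_{t+s}$. Then $a\circ f=X+f'b$. Since $f'(c)=0$, telescoping gives
$$\sum_{j\ge0}\frac{(a-b)(v_j)}{Df^j(v)}=\sum_{j\ge0}\frac{X(f^jc)}{Df^j(v)}=\mathcal J_c(s). \tag{4.1}$$

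Apply Proposition 4 with all $h_j=h$ and $\delta=C|s|$. All arguments of $W_{c,k}$ equal $\mathcal J_c(s)+O(|s|^2)$. Since $\varphi\circ B_s=\varphi+O(|s|)$, we obtain
$$\int\varphi\circ f_{t+s}^N\circ B_s\,d\mu=R(t)+\sum_c\rho(c)W_c(\mathcal J_c(s))+O(|s|^{1/2+\eta}).$$
The density $(B_s)_*\rho$ is supported in $M'$ and gives equal mass to its components. If $t+s\in E_k$, then (2.8) for $f_{t+s}$ shows that the left side is $R(t+s)+O(\theta^{N/2})$. This proves (ii).

### 4.2 Mixing of the noisy chain

Put $\delta=2\xi$ and $N_0=\lceil\log^2(1/\delta)\rceil$, and keep $\alpha,\beta$ from §3. Write the chain as $x_n=f(x_{n-1})+\omega_n$. Let $P$ be its transition operator on measures.

**Lemma 5.** *For small $\xi$ and $|s|\le\xi$, the operator $P^{2N_0}$ contracts total variation by a factor $\frac34$ on signed measures with zero mass on each $M_i$.*

*Proof.* Fix $x_0$. Let $g$ be the density of $x_1$, so that $[g]_a\le C\min(1,a/\xi)$. Let $U=\{x:d_V(fx)\le\beta^2\}$. Errors $o(1)$ between measures are in total variation, uniformly as $\xi\to0$.

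*Starting in $U$.* Here $\xi^{1/2}g$ and its translates by $O(\delta)$ are packets. Iterating (3.3) gives
$$T_{\omega_{k+1}}L\cdots T_{\omega_2}Lg=L^kT_zg+O(k\delta^\eta),\qquad |z|\le C\delta.$$
By (2.8), for $N_0\le n\le2N_0$ the law of $x_n$ is within $o(1)$ of the appropriate $\rho^i$.

*Orbits avoiding $U$.* Call an orbit surviving if $x_0,\dots,x_{N_0}\notin U$. Such an orbit has $d_V(x_1)\ge\beta^2/2$, and $d(x_j)\gtrsim\beta$ for $j\le N_0$. By (2.5),
$$r_n(x)\gtrsim\min\big(d_V(x),\ \min_{j<n}d(f^jx)^2\big). \tag{4.2}$$
Fix $\omega_2,\omega_3,\dots$ and a large constant $C_1$. Using the branch $\psi$ of $f^{-n}$ at $x$, define
$$\Theta_n(x)=\psi\Big(f^nx+\omega_{n+1}\min\big(1,C_1r_n(x)/\beta^2\big)\Big).$$
The displacement inside $\psi$ is at most $C_1\delta^{2\alpha}r_n(x)$. By (2.3), $\Theta_n$ extends to a homeomorphism of $M$ that fixes $V$ and the critical points of $f^n$, with $\Theta_n'=1+O(\delta^{2\alpha})$. By (2.4), it changes $d_V(x)$ and each $d(f^jx)$, $j<n$, by a factor $1+O(\delta^{2\alpha})$.

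Let $y_0=x_1$ and $y_n=\Theta_n(y_{n-1})$. We claim that on a surviving orbit, $f^n(y_n)=x_{n+1}$ for $n\le N_0$. Suppose this holds up to $n-1$. Then $d_V(y_{n-1})\sim d_V(x_1)$, and $d(f^jy_{n-1})\sim d(x_{j+1})$ for $j<n$. By (4.2), the minimum in the definition of $\Theta_n(y_{n-1})$ equals $1$, which gives the claim for $n$.

The map $\Theta=\Theta_{N_0}\circ\cdots\circ\Theta_1$ does not depend on $x_1$, and $\Theta'=1+o(1)$. On the support of $g$ it is a translation up to $o(\xi)$. By (2.2), $\Theta_*g$ is within $o(1)$ of a translate of $g$.

The surviving part of the conditional law of $x_{N_0+1}$ is dominated by $L^{N_0}\Theta_*g$. By (2.8), it is therefore dominated by the appropriate $\rho^i$, up to $o(1)$. This remains true after averaging over the noise. It also persists until time $2N_0$, because $\|P\rho^i-\rho^{i+1}\|\le C\delta^{1/2}$.

*Conclusion.* Let $a$ be the survival probability. Apply the first case at the first visit to $U$. Up to $o(1)$, the law of $x_{2N_0}$ is $(1-a)\rho^i+G$, where $0\le G\le\rho^i$ and $\int G=a$. Both this law and $\rho^i$ dominate $(1-a)\rho^i+aG$, whose mass is $1-a+a^2\ge\frac34$.

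Hence the laws from any two starting points in the same component overlap in mass at least $\frac12-o(1)$. This gives the contraction. ∎

### 4.3 The noisy formula

By Lemma 5 there is a unique stationary probability. With $N$ as in Proposition 4, its density is
$$P^N\rho+\sum_{n\ge N}P^n(P-1)\rho .$$
We have $P=T_sP_0$, where $P_0:L^1\to W^{1,1}$ has norm $O(1/\xi)$. So $P$ is strongly $C^1$ in $s$, its derivative has norm $O(1/\xi)$, and the range of the derivative has zero mass on each component.

By Lemma 5, the $n$-th term of the series has $C^1$-norm in $s$ at most $Cn\xi^{-1}e^{-n/(CN_0)}$. Thus $R_\xi$ is $C^1$, and it differs from $\int\varphi\,P^N\rho$ by $O(\xi)$ in $C^1$.

Now take expectations in Proposition 4, with the $h_j$ the random translations. The law of $(\omega_1,\dots,\omega_N)$ is invariant under cyclic shifts. So the main term is
$$\sum_c\rho(c)\sum_{k<N}\mathbb E\,W_{c,k}\Big(\sum_{i<N}\frac{s+\xi\Omega_i}{Df^i(v)}\Big).$$
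The error in Proposition 4 is a function of $(\omega_1,\dots,\omega_N)$ alone, and is bounded by $C\delta^{1/2+\eta}$. The law of this vector is $CN/\xi$-Lipschitz in $s$ in total variation. So the derivative of the expected error is $O(N\xi^{-1/2+\eta})$.

Finally, extending both sums to infinity costs $O(\xi)$ in $C^1$. This follows from (3.1), letting the derivative fall on the density of $\xi\Omega_0$. Theorem A is proved. ∎

## 5. Typical parameters

Fix a rational $\gamma\in[\sqrt\theta,1)$ and put
$$\Gamma_n(x)=\sum_{j<n}\min\big(1,\gamma^{n-j}/d(f^jx)\big).$$
Then $\Gamma_{n+n'}(x)\le\Gamma_n(x)+\Gamma_{n'}(f^nx)$. By (2.1), and as in the counting of shadows in [PR],
$$\sum_{n\le n_1}\Gamma_n(v)\le C\sum_{j<n_1}\log\frac e{d(v_j)}\le Cn_1. \tag{5.1}$$

A **scaling limit** consists of a sequence of scales $\ell\to0$, common to all critical points, and times $n_c=n_c(\ell)$, such that for each $c$:

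- $\Gamma_{n_c}(v)$ is bounded;
- the maps $y\mapsto f^{n_c}(v+\ell y)$ converge in $C^1$ near $0$ to a map $\phi_c$.

It has **targets** $x_c=\phi_c(0)$. It has **order** $m$ if for each $c$ there is $A_c\ne0$ with $\phi_c'(y)\sim mA_cy^{m-1}$ as $y\to0$.

**Proposition 6.** *Assume transversality on $E$. For almost every $t\in E$, every choice of periodic points $p_c\in\Lambda$, and every power of two $m$, there is a scaling limit of order $m$ with targets $p_c$.*

We call such parameters **typical**.

*Proof.* **Step 1: common good scales.** Fix $t\in E$ and $B>\sup|f''|$. For each $c$ define
$$\Delta_0=\ell,\qquad\Delta_{j+1}=\Delta_j(|f'(v_j)|+B\Delta_j),\qquad\nu_j=\frac{B\Delta_j}{|f'(v_j)|+B\Delta_j}\asymp\min\Big(1,\frac{\Delta_j}{d(v_j)}\Big).$$
Then $f^jB(v,\ell)\subset B(v_j,\Delta_j)$ and $\Delta_j\ge D_j\ell$. Let $n(\ell)\le C\log(1/\ell)$ be the first $n$ for which $\Delta_n$ exceeds a small fixed constant. We have
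$$\frac{d\log\Delta_n}{d\log\ell}=\prod_{j<n}(1+\nu_j)\ge1+\sum_{j<n}\nu_j .$$
On $\{\ell:n(\ell)=n\}$, the function $\log\Delta_n$ ranges in an interval of bounded length. Hence
$$\int_{\{n(\ell)=n\}}\Big(1+\sum_{j<n}\nu_j\Big)\frac{d\ell}{\ell}\le C.$$
Together with (5.1), this shows that
$$\sum_c\Big(\Gamma_{n(\ell)}(v)+\sum_{j<n(\ell)}\nu_j\Big)$$
has bounded logarithmic averages as $\ell\to0$. We fix a sequence $\ell\to0$ along which it is bounded.

**Step 2: reaching a large scale.** Write $n=n(\ell)$. Only boundedly many $j<n$ have $\Delta_j>d(v_j)/2$. Start with $B(v,\ell)$. At each such $j$, shrink the interval by a bounded factor so that its $j$-th image is at distance $\gtrsim\Delta_j$ from $\mathcal C$. At the other steps, both $|f'|$ on the image and $\Delta_{j+1}/\Delta_j$ equal $|f'(v_j)|e^{O(\nu_j)}$.

By induction we obtain $J_c\subset B(v,\ell)$ with $|J_c|\asymp\ell$ such that, for $j<n$ and $x\in f^jJ_c$,
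$$d(x)\gtrsim\Delta_j+d(v_j),\qquad|f'(x)|=e^{O(\nu_j)}\Delta_{j+1}/\Delta_j. \tag{5.2}$$
So $|Df^j|\asymp\Delta_j/\ell\ge D_j$ on $J_c$ for $j\le n$, and $|f^nJ_c|\asymp1$. Along a subsequence, $f^nJ_c$ contains a fixed arc.

**Step 3: hitting the targets.** Let the points $x_c$ be all periodic, or let $x_c=c$ for all $c$. These points and the critical points continue smoothly to nearby parameters. For $Q,\varepsilon>0$, consider the following condition on a nearby parameter: there are $\ell<\varepsilon$ and times $n_c$ such that, for all $c$,
$$|v_{n_c}-x_c|<\varepsilon,\qquad Q^{-1}\le\ell D_{n_c}\le Q,\qquad\sum_{j<n_c}\frac{\ell D_j}{d(v_j)}\le Q,\qquad\Gamma_{n_c}(v)\le Q. \tag{5.3}$$
All quantities in (5.3) refer to the nearby map, with $\gamma$ kept fixed. Let $G(Q,\varepsilon)$ be the interior of the set of these parameters. We claim that for some $Q$ and every $\varepsilon$, the set $G(Q,\varepsilon)$ has positive upper density at $t$.

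By condition 3, the fixed arc of Step 2 has an interior point $x_c^*$ that is eventually mapped to $x_c$. Its orbit does not meet $\mathcal C$ on the way, because no critical value is ever mapped to a critical or periodic point. Let $y_c\in J_c$ satisfy $f^n(y_c)=x_c^*$; it is at distance $\gtrsim\ell$ from $\partial J_c$. By transversality there is $s_0=O(\ell)$ with
$$v+\mathcal J_c(s_0)=y_c\quad\text{for all }c.$$

Let $\varepsilon'$ be small and $|s-s_0|\le\varepsilon'\ell$. Let $\tilde v_j$ be the orbit of the critical value of $\tilde f=f_{t+s}$. Choose $k$ with $\sum_{j\ge k}1/D_j\le\varepsilon'$. For $\ell$ small, Taylor's formula gives $\tilde v_k=f^k(y^{(k)})$ with $|y^{(k)}-y_c|\le C\varepsilon'\ell$.

Since $\tilde f-f=O(\ell)$, induction gives $\tilde v_j=f^j(y^{(j)})$ for $k<j\le n$, with $|y^{(j)}-y^{(j-1)}|\le C\ell/D_j$. All these points stay within $C\varepsilon'\ell$ of $y_c$, hence in $J_c$. In particular $|\tilde v_n-x_c^*|\le C\varepsilon'$.

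For $j\ge k$ we have $\ell\le\varepsilon'\Delta_j$. The derivative and the critical points change by $O(\ell)$, so (5.2) also holds for $\tilde f$ at $\tilde v_j$. For $j<k$, the perturbed orbit and its derivatives converge to the unperturbed ones as $\ell\to0$. Hence
$$\ell|D\tilde f^j(\tilde v_0)|\asymp\Delta_j\quad(j\le n),\qquad\tilde d(\tilde v_j)\gtrsim\Delta_j+d(v_j)\quad(j<n),$$
with constants independent of $\varepsilon'$.

Append the fixed orbit segment from $x_c^*$ to $x_c$. For $\varepsilon'$ small enough, we get (5.3) on the whole ball $B(t+s_0,\varepsilon'\ell)$, with $Q$ independent of $\varepsilon$. This proves the claim.

**Step 4: order one.** Countably many local continuations and rational values of $\gamma,Q,\varepsilon$ suffice for all $t\in E$. Apply the Lebesgue density theorem to the complements of the corresponding sets $G(Q,\varepsilon)$. It follows that for almost every $t\in E$ and each choice of targets, there is $Q$ such that $f_t$ itself satisfies (5.3) for every $\varepsilon$.

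The third bound in (5.3) and the usual telescoping distortion estimate [Sh, Lemma 2.1] give $|D^2f^{n_c}/Df^{n_c}|\le CQ/\ell$ on $B(v,\ell/(CQ))$. By the Arzelà–Ascoli theorem there is a scaling limit of order one with targets $x_c$.

**Step 5: doubling the order.** Let $(\ell,n_c,\phi_c)$ have order one and targets $c$. Let $(\ell',n_c',\tilde\phi_c)$ have order $m$ and targets $p_c$. As $\ell'\to0$,
$$\big(f(\phi_c(\sqrt{\ell'}y))-v\big)/\ell'\to a_cy^2\quad\text{in }C^1,\qquad a_c=\tfrac12f''(c)\phi_c'(0)^2\ne0.$$
Use the scales $\ell\sqrt{\ell'}$ and the times $n_c+1+n_c'$, with $\ell$ small enough in terms of $\ell'$. The limit maps are $\tilde\phi_c(a_cy^2)$, and $\Gamma$ stays bounded by subadditivity. This is a scaling limit of order $2m$ with targets $p_c$. ∎

## 6. Roughness of the response function

Subtract from $\varphi$ its $\mu$-mean on each $M_i$. This does not change $W_c$. Put
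$$\Phi(g)=\sum_{k\ge0}\int\varphi\,L^kg,\qquad S(p)=\frac{\varphi_k(p)}{\log|Df^k(p)|}\quad\text{for }f^k(p)=p .$$
By (2.8), for every arc $I\subset M$,
$$\sum_k\Big|\int\varphi\,L^k1_I\Big|\le C|I|\log(e/|I|),\qquad\Phi(1_I)=\int_I\varphi_n+\Phi(L^n1_I). \tag{6.1}$$
Let $I_u=\varsigma_c[0,u]$. Writing $\sigma_c$ as a superposition of indicator functions gives
$$W_c(z)=\frac{b_c}2\int_0^{r_*}\big[\Phi(1_{v+z+I_u})-\Phi(1_{v+I_u})\big]u^{-3/2}\,du. \tag{6.2}$$

**Proposition 7.** *Let $t$ be typical and let $p_c\in\Lambda$ be periodic points. There are scales $\ell_m\to0$, indexed by the powers of two, such that for every $c$, locally uniformly in $z\in\mathbb R$,*
$$\frac{W_c(\ell_mz)}{m\,\ell_m^{1/2}}\longrightarrow-2\pi b_c\,S(p_c)\,(\varsigma_cz)_+^{1/2}.$$

We first prove three lemmas.

**Lemma 8.** *If $\varphi$ is nontrivial, $S$ takes both signs. If $\varphi$ is trivial, then $S\equiv0$ and the sums $\varphi_n$ are uniformly bounded on $\Lambda$.*

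*Proof.* It suffices to show that $S\le0$ implies that the $\varphi_n$ are uniformly bounded, since we can apply this to $\pm\varphi$.

Given $x\in\Lambda$ and $n$, choose an arc $I\subset\Lambda$ containing $x$ with $|f^nI|=\hat r$. By condition 3 and compactness, $f^{n+n'}(I)$ covers $I$ (in the lift, an integer translate of $I$) for some bounded $n'$. So $I$ contains a point $p$ fixed by $f^{n+n'}$. By (2.9), $\varphi_n(x)\le\varphi_{n+n'}(p)+C\le C$.

Thus $u=\sup_{n\ge0}\varphi_n$ is bounded, and $u\ge\varphi+u\circ f$. Both sides have the same $\mu$-integral, so equality holds almost everywhere. Hence $|\varphi_n|\le C$ almost everywhere, and everywhere on $\Lambda$ by continuity. ∎

**Lemma 9.** *Let $q\ge2$. Suppose that $f^n$ has at most $q$ monotone branches on $I$, that $|f^nI|\le1$, and that $|f^nI'|\ge a(|I'|/|I|)^q$ for all arcs $I'\subset I$. Then*
$$|\Phi(L^n1_I)|\le C_q|I|\log(e/a).$$

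*Proof.* Each branch contributes to $L^n1_I/|I|$ a convex function $G$ with $\int G\le1$. So $\{G>y\}$ consists of at most two arcs $A$. They satisfy $y|A|\le\int_AG\le(|A|/a)^{1/q}$. By (6.1) it suffices to bound
$$\int_0^\infty\sum_A|A|\log(e/|A|)\,dy.$$
For $y\ge a^{-2}$ we have $|A|\le y^{-1-1/(2q)}$, and this range contributes at most $C_q$. For $y\le a^{-2}$, the arcs with $|A|\ge a^4$ contribute at most $\log(e/a^4)\int G$, and the others at most $C$. ∎

**Lemma 10.** *Suppose $\Gamma_n(v)\le Q$ and $Q^{-1}\le|f^nB(v,\ell)|\le\hat r$. If $T\ge1$ and $I\subset B(v,T\ell)\subset B(v,2r_*)$, then*
$$\big|\Phi(1_I)-|I|\varphi_n(v)\big|\le C_Q|I|\log(8T^2\ell/|I|).$$

*Proof.* Put $J=B(v,T\ell)$. Let $n'\le n$ be maximal such that
$$|f^jJ|\le\gamma^{n-j}/\sup|f'|\quad\text{for all }j<n'.$$
Then $|f^{n'}J|\le1$ and $\sum_{j<n'}\min(1,|f^jJ|/d(v_j))\le Q$.

At most $2Q$ of these steps have $|f^jJ|>d(v_j)/2$. At such a step, the relative length of a subarc is at worst squared, up to a constant. This is because $|fA|\asymp|A|(|A|+d(x))$ for every arc $A\ni x$. The other steps have bounded total distortion. So for some $q=q(Q)$, the map $f^{n'}$ has at most $q$ branches on $J$, and
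$$|f^{n'}I'|\ge q^{-1}|f^{n'}J|\,(|I'|/|J|)^q\qquad(I'\subset J). \tag{6.3}$$

Take $I'=B(v,\ell)$ and use (2.9). This gives $|f^{n'}J|\le CT^q\gamma^{2(n-n')}$. By maximality of $n'$, we get $n-n'\le C\log2T$.

Consequently $|f^{n'}J|\ge(2T)^{-C}$, and $\varphi_{n'}=\varphi_n(v)+O(\log2T)$ on $J$. Now apply (6.1) and Lemma 9 at time $n'$, with $a=q^{-1}(2T)^{-C}(|I|/|J|)^q$. ∎

*Proof of Proposition 7.* Take a scaling limit of order $m$ with targets $p_c$. After multiplying the scales by a constant, we may assume that convergence holds on $[-1,1]$ and that Lemma 10 applies. Fix $c$ and drop it from the notation.

**Passing to the limit.** For intervals $I\subset\mathbb R$ put
$$\Psi_\ell(I)=\ell^{-1}\Phi(1_{v+\ell I})-|I|\varphi_n(v).$$
This function of intervals is additive. By Lemma 10,
$$|\Psi_\ell(I)|\le C_m|I|\log(8T^2/|I|)\qquad(I\subset[-T,T],\ 1\le T\le2r_*/\ell). \tag{6.4}$$
Apply the Arzelà–Ascoli theorem to the primitives. Along a subsequence, common to all $c$, we get $\Psi_\ell\to\Psi$, and $\Psi$ satisfies (6.4) for all $T\ge1$. By (6.2) and dominated convergence, locally uniformly in $z$,
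$$\ell^{-1/2}W(\ell z)\to\mathcal W\Psi(z):=\frac b2\int_0^\infty\big[\Psi(z+I_u)-\Psi(I_u)\big]u^{-3/2}du. \tag{6.5}$$

**The singularity of $\Psi$ at $0$.** Put
$$\mathcal E(I)=\Psi(I)+S(p)\int_I\log\big(2|A||y|^m\big)\,dy.$$
We claim that there is $y_0=y_0(m)>0$ such that
$$|\mathcal E(I)|\le C|I|\log\Big(\frac{em\,\sup_I|y|}{|I|}\Big)\qquad(I\subset[-y_0,y_0]), \tag{6.6}$$
with $C$ *independent of $m$*.

First let $I=\pm[y_1,y_2]$ with $0<y_1<y_2\le y_0$ and $(y_2/y_1)^m\le2$. Put $u=2|A|y_2^m$. If $y_0$ is small, then $\phi(I)\subset B(p,u)$ and $|\phi'|\asymp mu/y_2$ on $I$.

Since $p$ is repelling, there is $k$ such that on $B(p,u)$,
$$|Df^k|\asymp1/u,\qquad\varphi_k=S(p)\log(1/u)+O(1),$$
and $|f^kB(p,u)|\le1$. By (2.9), $\varphi_n=\varphi_n(v)+O(1)$ on $B(v,\ell)$. None of these constants depends on $m$.

For small $\ell$, Lemma 9 applies to $f^{n+k}$ on $v+\ell I$, with $q=2$ and $a\asymp|I|/y_2$. By (6.1),
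$$\Psi(I)=|I|S(p)\log(1/u)+O\big(|I|\log(ey_2/|I|)\big).$$
This gives (6.6) for such $I$. Any other interval is a finite or countable union of such intervals with $\sqrt2\le(y_2/y_1)^m\le2$. Each of these has length $\asymp y_2/m$, so (6.6) follows by summation.

**Conclusion.** The operator $\mathcal W$ annihilates constant densities, and
$$\int_0^\infty y^{-1/2}\log|1+\zeta/y|\,dy=2\pi\,\zeta_+^{1/2}\qquad(\zeta\in\mathbb R).$$
Therefore
$$\mathcal W\Psi(z)=-2\pi b\,mS(p)(\varsigma z)_+^{1/2}+\mathcal W\mathcal E(z).$$
For small $z$ and $u\le y_0/2$, (6.6) gives
$$|\mathcal E(z+I_u)-\mathcal E(I_u)|\le C\min(u,|z|)\big(\log(em)+\big|\log(u/|z|)\big|\big).$$
By (6.4), the range $u\ge y_0/2$ contributes $O_m(|z|\log(1/|z|))$ to $\mathcal W\mathcal E(z)$. So there is $z_m>0$ such that $|\mathcal W\mathcal E(z)|\le C|z|^{1/2}\log(em)$ for $|z|\le z_m$ and all $c$.

Take $\ell_m=\ell z_m/m$, with $\ell$ far enough along the subsequence in (6.5). Since $\log(em)/m\to0$, the proposition follows. ∎

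### Proof of Theorem B

Let $t$ be typical and $\varphi$ nontrivial. By Lemma 8 we may prescribe the sign of each $S(p_c)$.

(i) Replacing $e$ by $-e$ if necessary, assume $\varsigma_c\mathcal J_c(e)>0$ for some $c$. Choose $t_m=t+\ell_m(e+o(1))\in A$. By Theorem A(ii) and Proposition 7,
$$\frac{R(t_m)-R(t)}{m\,\ell_m^{1/2}}\to-2\pi\sum_c\rho(c)b_cS(p_c)\,(\varsigma_c\mathcal J_c(e))_+^{1/2}.$$
The limit can be made positive or negative, and $m\to\infty$. This proves (i).

(ii) The variable $Y_c=\sum_j\Omega_j/Df^j(v)$ is bounded, has mean zero, and has a density $q_c$ of bounded variation. In particular it takes both signs with positive probability. Moreover
$$\partial_s\,\mathbb E\,W_c(sj_c+\xi Y_c)\big|_{s=0}=-j_c\,\xi^{-1}\int W_c(\xi y)\,dq_c(y).$$
Take $\xi=\ell_m$. Theorem A(i) and Proposition 7 give
$$\frac{R_\xi(0)-R(t)}{m\,\xi^{1/2}}\to-2\pi\sum_c\rho(c)b_cS(p_c)\,\mathbb E(\varsigma_cY_c)_+^{1/2},$$
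$$\frac{\xi^{1/2}R_\xi'(0)}m\to-\pi\sum_c\rho(c)b_cS(p_c)\,\varsigma_cj_c\int_{\varsigma_cy>0}|y|^{-1/2}q_c(y)\,dy .$$
Again each limit can be given either sign, the second one provided that some $j_c\ne0$.

For the last assertion, a subset of $E$ of positive measure meets some $E_k$ in a set $A$ of positive outer measure. Almost every $t\in A$ is typical and is a density point of $\overline A$. At such a point (i) applies. ∎

## 7. The quadratic and Arnold families

### Proof of Corollary C

By Lyubich [Ly] and Avila–Moreira [AM], almost every parameter without an attracting cycle is Collet–Eckmann and at most finitely renormalizable. Discard the countably many parameters with a preperiodic critical point.

The attractor $\Lambda$ is then a cycle of disjoint intervals on which the return map is topologically exact [dMvS]. Its endpoints lie on the critical orbit and eventually enter $\operatorname{int}\Lambda$. So a suitable small neighbourhood $M$ makes $(f_t,M)$ a CE attractor.

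Finally, $\mathcal J_c(s)=j_cs$, and $j_c\ne0$ at every Collet–Eckmann parameter by Levin [Le] and Avila [A]. ∎

### Proof of Corollary D

For $\epsilon>1$ the Schwarzian derivative of $F$ has the sign of
$$\epsilon\cos2\pi x-\epsilon^2-\tfrac12\epsilon^2\sin^22\pi x<0.$$
The two critical values coincide modulo $1$ for only countably many $\epsilon$. For fixed $\epsilon$ and $k\ne k'$, the analytic function $F^k(c)-F^{k'}(c)=(k-k')\tau+O(1)$ is an integer for only countably many $\tau$. After removing a null set from $\mathcal D$, we therefore have CE attractors with $M=\mathbb T$.

**Transversality.** We adapt the quadratic differential argument of [Le, A]. Regard $\mathcal J_c$ as a linear form on $X\in\operatorname{span}(1,\sin2\pi z)$. Suppose $\sum_ca_c\mathcal J_c=0$ with $a_c$ real. On the cylinder $\mathbb C/\mathbb Z$ put
$$Q(z)=\sum_ca_c\sum_{j\ge0}\frac{\pi\cot\pi(z-v_j)}{DF^j(v)} .$$
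The residues sum to $\sum_ca_c\mathcal J_c(1)=0$. So $Q$ decays exponentially at both ends and is integrable.

Let $u$ be smooth and compactly supported. Choose $X$ in the complex span with $X(c)=u(F(c))$ at both critical points. These are the only critical points on the cylinder. Thus $\tilde u=(u\circ F-X)/F'$ is bounded and locally Lipschitz, and
$$\bar\partial\tilde u=(\bar\partial u\circ F)\,\overline{F'}/F'.$$
By the Cauchy–Pompeiu formula and the telescoping identity (4.1),
$$\int Q\,\bar\partial(u-\tilde u)=-\pi\sum_ca_c\mathcal J_c(X)=0 .$$
Put $F_*Q(w)=\sum_{F(z)=w}Q(z)/F'(z)^2$. After a change of variables, the last identity says that $Q-F_*Q$ is holomorphic. It is also integrable on the cylinder, so it vanishes.

Hence there is equality in $\int|F_*Q|\le\int|Q|$. This forces $Q(z)/F'(z)^2$ to be a nonnegative multiple of $Q(F(z))$ for almost every $z$.

Each critical value $v$ has a non-real preimage. Otherwise the entire function $F-v$, which has order one, would have finitely many zeros. It would then be a polynomial times $e^{az}$, contrary to its exponential growth in both imaginary directions. Let $\psi$ be the corresponding local inverse of $F$ at $v$.

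If $Q\not\equiv0$, then by symmetry it is not identically zero on either half-cylinder. On the upper half of a small disc at $v$, the meromorphic function $(Q\circ\psi)\,\psi'^2/Q$ is nonnegative, hence a positive constant. So in all cases $Q$ is bounded on this half-disc, and its residue $\lim_{y\downarrow0}iy\,Q(v+iy)$ at $v$ is zero.

The two critical values are distinct and not preperiodic, so one of them is not on the orbit of the other. Its residue is its coefficient $a_c$, which therefore vanishes. The other coefficient then vanishes for the same reason. So the family is transversal. In particular $j_c=\mathcal J_c(1)\ne0$ for some $c$.

**The rotation number.** It equals $\tau$ plus the average of $\varphi=-\frac\epsilon{2\pi}\sin2\pi x$. If $\varphi$ were trivial, Lemma 8 would make $F^n(x)-x-n\,\mathrm{rot}_0$ uniformly bounded, contradicting the growth of arcs.

Mixing follows from Lemma 5, the upper bounds from Theorem A(i) and (1.2), and the oscillation from Theorem B(ii). By Fubini's theorem, for almost every $\epsilon$ almost every $\tau\in\mathcal D_\epsilon$ is typical. Theorem B(i), with $e$ the $\tau$-direction, then gives the statement about $\mathrm{rot}_0$.

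**The measure of $\mathcal D_\epsilon$.** Takahasi [T] proved that for some $\lambda_0>0$, the set of $\tau\in[0,1]$ with $D_n\ge\epsilon^{\lambda_0n}$ for all $n$ and both critical points has measure tending to $1$ as $\epsilon\to\infty$. We check that arcs grow for these parameters when $\epsilon$ is large. The constants below are absolute.

Let $|J|\le1$. Put $\Delta=|J|+\operatorname{dist}(J,\mathcal C)$, and let $c$ be the nearest critical point. Then $|FJ|\asymp\epsilon\Delta|J|$ and $FJ\subset B(v,C\epsilon\Delta^2)$.

For a small constant $\kappa$, let $j\ge0$ be least with $\epsilon\Delta^2D_j\ge\kappa2^{-j}d(v_j)$. Then $F^j$ has bounded distortion on that ball, so $|F^{j+1}J|\asymp\epsilon\Delta D_j|J|$. Moreover
$$(\epsilon\Delta D_j)^2\ge\kappa2^{-j}\epsilon\,d(v_j)D_j\asymp2^{-j}D_{j+1},$$
which is large. So every arc of length at most $1$ eventually doubles in length. An arc of length at least $1$ gains at least $\epsilon/\pi-2$ in length at each step. Hence these parameters lie in $\mathcal D$. ∎

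## References

- [A] A. Avila, *Infinitesimal perturbations of rational maps*, Nonlinearity 15 (2002).
- [ABP] M. Aspenberg, V. Baladi, T. Persson, *A parameter ASIP for the quadratic family*, arXiv:2212.12202.
- [AM] A. Avila, C. G. Moreira, *Statistical properties of unimodal maps: the quadratic family*, Ann. of Math. 161 (2005).
- [B] V. Baladi, *Linear response, or else*, Proc. ICM 2014, arXiv:1408.2937.
- [BBS] V. Baladi, M. Benedicks, D. Schnellmann, *Whitney–Hölder continuity of the SRB measure for transversal families of smooth unimodal maps*, Invent. Math. 201 (2015).
- [BLS] H. Bruin, S. Luzzatto, S. van Strien, *Decay of correlations in one-dimensional dynamics*, Ann. Sci. ÉNS 36 (2003).
- [BS1] V. Baladi, D. Smania, *Linear response for smooth deformations of generic nonuniformly hyperbolic unimodal maps*, Ann. Sci. ÉNS 45 (2012).
- [BS2] V. Baladi, D. Smania, *Fractional susceptibility functions for the quadratic family: Misiurewicz–Thurston parameters*, Comm. Math. Phys. 385 (2021).
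- [dLS] A. de Lima, D. Smania, *Central limit theorem for the modulus of continuity of averages of observables on transversal families of piecewise expanding unimodal maps*, arXiv:1503.01423.
- [dMvS] W. de Melo, S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.
- [GM] S. Galatolo, H. Marsan, *Quadratic response and speed of convergence of invariant measures in the zero-noise limit*, arXiv:2007.05339.
- [GS] J. Graczyk, S. Smirnov, *Non-uniform hyperbolicity in complex dynamics*, Invent. Math. 175 (2009).
- [Le] G. Levin, *On an analytic approach to the Fatou conjecture*, Fund. Math. 171 (2002).
- [Ly] M. Lyubich, *Almost every real quadratic map is either regular or stochastic*, Ann. of Math. 156 (2002).
- [M+] L. Marangio, J. Sedro, S. Galatolo, A. Di Garbo, M. Ghil, *Arnold maps with noise: differentiability and non-monotonicity of the rotation number*, arXiv:1904.11744.
- [PR] F. Przytycki, S. Rohde, *Porosity of Collet–Eckmann Julia sets*, Fund. Math. 155 (1998).
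- [R1] D. Ruelle, *Differentiating the absolutely continuous invariant measure of an interval map f with respect to f*, Comm. Math. Phys. 258 (2005).
- [R2] D. Ruelle, *Structure and f-dependence of the a.c.i.m. for a unimodal map f of Misiurewicz type*, Comm. Math. Phys. 287 (2009).
- [RL] J. Rivera-Letelier, *Asymptotic expansion of smooth interval maps*, Astérisque 416 (2020).
- [Se] J. Sedro, *Pre-threshold fractional susceptibility functions at Misiurewicz parameters*, Nonlinearity 34 (2021).
- [Sh] W. Shen, *On stochastic stability of non-uniformly expanding interval maps*, Proc. London Math. Soc. 107 (2013).
- [T] H. Takahasi, *Asymptotic likelihood of chaos for smooth families of circle maps*, arXiv:0908.0448.
- [Y] L.-S. Young, *Recurrence times and rates of mixing*, Israel J. Math. 110 (1999).
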